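# Smoothing Fano threefolds in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction. 1. The anticanonical system. 2. The Cartier operator at a complete intersection point. 3. Obstructions for Fano threefolds. 4. Smoothings.

## Introduction.

Fano threefolds with mild singularities arise constantly in the study of smooth ones, as anticanonical models of blow-ups and as degenerations. Over $\mathbb C$ they are controlled by Namikawa's theorem [Na]: a Fano threefold with Gorenstein terminal singularities is a flat limit of smooth Fano threefolds. Smooth Fano threefolds have now been classified in positive characteristic as well [Ta]. This raises the

**Question.** Is a Fano threefold with Gorenstein terminal singularities in characteristic $p$ a flat limit of smooth Fano threefolds of the same characteristic?

To my knowledge this has been open even for ordinary double points. We answer it for all $p\ge5$, and for a larger class of singularities.

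**Theorem** (Theorem 4.3). *Let $X$ be a projective threefold over an algebraically closed field of characteristic $p\geq 5$, with isolated canonical local complete intersection singularities and $-K_X$ ample. Then $X$ is smoothable.*

Gorenstein terminal threefold points are isolated hypersurface singularities (see [Ko2] for arbitrary characteristic), so they are covered. Nothing is assumed about the Picard number, factoriality, liftability or Frobenius splitting of $X$. Characteristics $2$ and $3$ are not settled here.

There are two difficulties. First, the proofs over $\mathbb C$ rest on Hodge theory and on vanishing theorems for a resolution. Second, a deformation with smooth total space need not be a smoothing: every fibre of
$$xy+w^2+z^p=t$$
is singular. So we must control linear terms of the local equations as well as constant terms.

In §1 we show that $X$ is either anticanonically embedded or a double cover of a simple kind. In §2 we find quotients of the local $T^1$ whose duals are preserved by the inverse Cartier operator. The main step is in §3. For an anticanonically embedded $X$, a local-to-global obstruction produces a quadric containing the dual variety of $X$, and we prove that no such quadric exists. One consequence is

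**Theorem** (Corollary 3.5). *Let $X$ be a Fano threefold in characteristic $p\ge5$ with only ordinary double points and $-K_X$ very ample. Then its double points can be smoothed independently.*

In §4 we show that these quotients of $T^1$ suffice to exclude families like the one above, and we treat the double covers.

Over $\mathbb C$, the nodal case is due to Friedman [Fr]. Namikawa's theorem has been extended to other isolated singularities by Friedman and Laza [FL] and by Tenie [Te]. The technique of testing smoothability on a small quotient of $T^1$, and dualizing to a statement about $H^1(\Omega^1)$, comes from Namikawa and Steenbrink [NS] and Gross [Gr, §3]. The geometry in §1 is known over $\mathbb C$; see Jahnke and Radloff [JR] for the case with base points.

In characteristic $p$, Kawakami and Tanaka [KT] proved Akizuki–Nakano vanishing and liftability for smooth Fano threefolds. Iterating the Cartier operator to prove vanishing goes back to Hara [Ha] and is also used in [KT]. Lemma 1.2 is an argument of Ekedahl and Kollár, applied to Fano threefolds in [SB].

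## 1. The anticanonical system

**(1.1)** We work over an algebraically closed field $k$ of characteristic $p\ge5$. A *Fano threefold* means a normal projective threefold $X$ with isolated local complete intersection (lci) singularities and $A=-K_X$ ample. It is *canonical* if $K_W-\pi^*K_X$ is effective for every proper birational $\pi:W\to X$ with $W$ normal. It is *smoothable* if it is a fibre of a flat projective family over a smooth connected $k$-curve whose general fibre is smooth.

Let $U$ be the smooth locus of $X$. Let $\Omega$ be the sheaf of Kähler differentials and $T_X$ its dual. Put
$$\mathcal O(m)=\mathcal O_X(mA),\qquad R=\bigoplus_m H^0(\mathcal O(m)),\qquad V=R_1,\qquad A^3=2g-2 .$$
Pull-backs of $A$ are also written $A$.

If $\xi$ is a vector field on a smooth variety and $x$ is a point, then
$$h\longmapsto\sum_{i=0}^4(\xi^ih)(x)\,t^i/i!$$
is a ring homomorphism to $k[t]/(t^5)$. We call this $k[t]/(t^5)$-point the *arc of $\xi$ at $x$*.

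**Lemma 1.2.** *For a Fano threefold, $H^1(\mathcal O(-m))=0$ for $m\ge1$ and $H^i(\mathcal O_X)=0$ for $i>0$. Moreover $g\ge2$ is an integer and $\dim V\ge g+2$.*

*Proof.* On an lci threefold, a map from a smooth curve $C$ meeting the smooth locus deforms in dimension at least $-K\cdot C+3\chi(\mathcal O_C)$ [Ko1, II.1.3]. So bend and break [Ko1, II.5] applies to such curves.

Suppose $m\ge1$ is maximal with $H^1(\mathcal O(-m))\ne0$. A non-zero class is then killed by Frobenius. It defines a degree $p$ cover $X'\to X$, locally of the form $z^p=h$, with $X'$ integral and
$$-K_{X'}=(1+(p-1)m)A$$
[Ko1, II.6.1]. Bend and break gives a rational curve through a smooth point of $X'$ of anticanonical degree at most $4$. This is impossible as $p\ge 5$. By duality we also get $H^2(\mathcal O_X)=0$, and $H^3(\mathcal O_X)=0$ is clear.

Hence $\operatorname{Pic}^0X$ is an abelian variety of dimension $h^1(\mathcal O_X)$. If it is non-zero, some smooth curve $C\to X$ maps non-trivially to an abelian variety through $X$. Precompose with the $e$-th power of Frobenius, and break off rational curves until the $A$-degree is at most $3g(C)$. The degree in the abelian variety remains $p^e$ times a positive constant. For $e\gg0$ this contradicts the ampleness of $A$.

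Riemann–Roch and duality now give
$$\chi(\mathcal O(m))=\tfrac1{12}m(m+1)(2m+1)A^3+2m+1 .$$
So $\chi(\mathcal O(1))=g+2$. Since $H^2(\mathcal O(1))=H^3(\mathcal O(1))=0$, we are done. ∎

By the lemma, a section of $T_X(-j)$ with $j\ge1$ lifts to a derivation of $R$ of degree $-j$. In particular:

$(*)$ If $R_1,R_2,R_3$ generate the fraction field of $R$, then $H^0(T_X(-4))=0$.

**Definition 1.3.** A Fano threefold $X$ is *embedded* if $R$ is Cohen–Macaulay and generated by $V$, and $H^0(T_X(-1))=0$.

It is a *toric double cover* if there is a finite map $\rho:X\to T$ of degree two onto a projective toric variety, with $\rho_*\mathcal O_X=\mathcal O_T\oplus\mathcal O_T(-D)$, such that $2D\sim B_0$ for some divisor $0\le B_0\le2\partial$. Here $\partial$ is the reduced toric boundary.

If $R$ is Cohen–Macaulay and generated by $V$, it has regularity $3$, because $\omega_X=\mathcal O(-1)$. So the ideal of $X\subset\mathbb P^{g+1}$ is generated in degrees at most $4$.

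**Theorem 1.4.** *Let $X$ be a canonical Fano threefold. Then one of the following holds.*

1. *$X$ is embedded. This is the case whenever $A$ is very ample.*
2. *$X$ is a double cover of a smooth quadric, branched in a quartic section.*
3. *$X$ is a toric double cover, and $H^0(T_X(-4))=0$.*

The proof occupies the rest of this section. Let $\pi:W\to X$ be the normalized blow-up of the base ideal of $|A|$, and let $\psi:W\to Y$ be the morphism onto the anticanonical image. Write $A=M+E$ with $M=\psi^*\mathcal O_Y(1)$ and $E$ effective Cartier. Then $A+M$ is ample on $W$. Also $K_W=-A+\Delta$, where $\Delta\ge0$ is exceptional and supported in $E$. We have
$$2g-2=A^3\ge A^2M\ge AM^2\ge M^3,$$
and $A^3=M^3$ only if $E=0$.

**(1.5) The case $\dim Y=3$.** Suppose first that $\psi$ is birational. The intersection $C$ of two general members of $|M|$ is an integral Gorenstein curve in the smooth locus of $W$. The image of $V$ in $H^0(C,M)$ has dimension at least $g$. If $M|_C$ were non-special, adjunction would give
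$$h^0(C,M)=-\tfrac12K_W\cdot C\le\tfrac12AM^2\le g-1 .$$
So it is special, and Clifford's inequality gives $M^3\ge2g-2$. Thus $E=0$, the curve $C$ has arithmetic genus $g$, and $V$ maps onto $H^0(\omega_C)$.

As $C$ is not hyperelliptic, its canonical ring is generated in degree one. This is Max Noether's theorem for integral Gorenstein curves [Sc], [CFM]. Apply induction on the degree to the two restriction sequences. It follows that $V$ generates $R$, and that the canonical ring of $C$ is the quotient of $R$ by a regular sequence. Hence $R$ is Cohen–Macaulay.

A non-zero derivation of $R$ of degree $-1$ is a constant vector field $q\in V^\vee$ tangent to the affine cone. Its arcs are $y+tq$. The equations of $X$ have degree at most $4$, so they vanish on these lines, and $X$ is a cone. On the normalized blow-up of the vertex, a general ruling has canonical degree $-2$. But this degree is at least $-1$, since $X$ is canonical. So there is no such derivation, and $X$ is embedded.

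Now suppose $\deg\psi\ge2$. Since $\deg Y\ge\dim V-3\ge g-1$, again $E=0$, and $X$ is a finite double cover of a variety $Y$ of minimal degree. By [EH], $Y$ is a smooth quadric, $\mathbb P^3$, the cone over the Veronese surface, or a rational normal scroll. Let $H$ be its hyperplane class. The class group is torsion-free, so the ramification formula gives $D\sim-K_Y-H$. The smooth quadric gives case 2.

The other varieties are toric, and it suffices to find $0\le H_0\le\partial$ with $H_0\sim H$. We can then take $B_0=2(\partial-H_0)$. For $\mathbb P^3$ or a cone, take the base of the cone.

Otherwise $Y$ is a smooth scroll of type $d_1\ge d_2\ge d_3\ge1$, with fibre $\Pi$ and fibre coordinates $x_i\in H^0(H-d_i\Pi)$. Here
$$2D\sim4H-2(d_1+d_2+d_3-2)\Pi.$$
If $d_3\ge3$, every section of $2D$ is divisible by $x_1^3$, contradicting the normality of $X$. So we may take for $H_0$ the sum of $\{x_3=0\}$ and $d_3$ distinct invariant fibres.

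In each case the anti-invariant part of $R_3$ is $H^0(K_Y+4H)\neq0$. By $(*)$ we are in case 3.

**Lemma 1.6.** *If $\dim Y\le2$, there are a small projective birational morphism $\tilde X\to X$ with $\tilde X$ normal, and a fibration $f:\tilde X\to Z$ over a smooth curve, such that $A$ is $f$-ample and the fibres $P$ satisfy $A^2P=1$. If $\dim Y=2$, then $Z=\mathbb P^1$. If $\dim Y=1$, the anticanonical map factors through $f$.*

*Proof.* We first find a rational fibration $X\dashrightarrow Z$, with general member $P\subset X$.

If $\dim Y=1$, take the Stein factorization of $\psi$. Then $M$ is numerically a sum of at least $g+1$ fibres. So $A^2M\le2g-2$ forces $A^2P=1$.

Let $\dim Y=2$. Put $d=\deg Y\ge g$, and let $\Gamma$ be a general fibre of $\psi$. It lies in the smooth locus of $W$. From $d(A\cdot\Gamma)=AM^2\le 2g-2$ we get $A\cdot\Gamma=E\cdot\Gamma=1$. Hence $\Gamma$ is integral, and exactly one component $E_0$ of $E$ dominates $Y$. It has multiplicity one in $E$ and maps birationally to $Y$. Every non-zero $s\in V$ vanishes to order exactly one along $E_0$.

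Let $a_0$ be the coefficient of $E_0$ in $\Delta$. Since $K_W\cdot\Gamma=a_0-1$ is even, $a_0\ge1$. So $\pi(E_0)$ is a point or a curve. We will use the identity
$$2g-2=d+AME+A^2E. \tag{$**$}$$
All components of $E$ contribute non-negatively. A fixed divisor of $|A|$ contributes positively. A component with image a curve $\tau$ contributes at least $A\cdot\tau$.

*Suppose $\pi(E_0)$ is a point $x$*, of embedding dimension $3+c$. Then $V$ injects into $\mathfrak m_x/\mathfrak m_x^2$. Choose $s_1,s_2,s_3\in V$ such that $s_2/s_1,s_3/s_1$ is a separating transcendence basis of $k(Y)=k(E_0)$. Trivialize $A$ near $x$. Then $ds_1\wedge ds_2\wedge ds_3$ has order exactly $2$ along $E_0$.

This form lies in $\mathfrak m_x^c\,\omega_X$, as the Jacobian ideal lies in $\mathfrak m_x^c$. Thus $a_0+c\le2$, so $\dim V\le4$. Hence $g=d=2$, and $Y$ is a quadric surface. By $(**)$ the base locus is finite. Choose a ruling of $Y$.

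*Suppose $\pi(E_0)$ is a curve $\sigma$*, with ideal $I$ and normalization $\nu:\tilde\sigma\to\sigma$ of genus $q$. Let $\mathcal G$ be the subsheaf of $\nu^*(I/I^2)(1)/\text{torsion}$ generated by $V$. The map $E_0\to Y$ factors rationally through $\mathbb P(\mathcal G)$. So $\mathcal G$ has rank two and $d\le\deg\mathcal G$.

The natural maps
$$\nu_*\omega_{\tilde\sigma}\to\omega_\sigma=\mathcal Ext^2(\mathcal O_\sigma,\omega_X)\to\mathcal Hom(\textstyle\bigwedge^2(I/I^2),\omega_X|_\sigma)$$
are isomorphisms at the generic point. They give a non-zero map $\det\mathcal G\otimes\omega_{\tilde\sigma}\to\nu^*\mathcal O(1)$. Therefore
$$g\le d\le\deg\mathcal G\le A\cdot\sigma+2-2q.$$
But $(**)$ gives $d+A\cdot\sigma\le2g-2$. So $q=0$ and equality holds throughout. Thus $g=A\cdot\sigma+2\ge3$, the curve $\sigma$ is the only positive-dimensional component of the base locus, and $\mathbb P(\mathcal G)\to Y$ is birational.

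In both cases $Y$ is ruled by lines parametrized by $Z=\mathbb P^1$. Let $P$ be the closure of the preimage of a general line.

Now return to $\dim Y\le 2$, and suppose a curve $\tau$ lies on all general $P$. We claim that two general members lie in a common $S\in|A|$. This is clear if $\dim Y=1$ or $g\ge3$. In the remaining case $\tau$ is not a base curve, so the two corresponding lines meet and lie in a plane.

Such an $S$ has multiplicity at least two along $\tau$, so $\tau\ne\sigma$. When $\dim Y=2$, a general $P$ therefore contains no base curve, and $A^2P=A\cdot\Gamma=1$. In all cases a third general member now gives
$$1=A\cdot S\cdot P\ge2A\cdot\tau,$$
which is absurd.

So $X\dashrightarrow Z$ is defined outside a finite set. The normalization $\tilde X$ of its graph has the required properties. ∎

**(1.7) The case $\dim Y\le2$.** The generic fibre of $f$ is a normal Gorenstein del Pezzo surface of degree one. For $p\ge5$ such a surface is geometrically normal [PW]. A normal Gorenstein del Pezzo surface over an algebraically closed field has $\chi(\mathcal O)=1$ [HW]. So for $m\geq0$ the bundle $f_*\mathcal O(m)$ has rank at least $1+m(m+1)/2$.

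Every closed fibre $P$ is integral, since it is a Cartier divisor of degree one on a normal variety. Take a basis of the fibre of $f_*\mathcal O(1)$, and let $u,v\in H^0(P,A)$ be two of its members. On the normalization of $P$ their divisors have degree one, so are distinct prime divisors. Hence $u,v$ have a single common zero, of multiplicity one. There $P$ is smooth, with local coordinates $u,v$.

A general member $C$ of this pencil avoids the finitely many non-Cohen–Macaulay points of $P$. It is an integral curve of arithmetic genus one, on which $A$ is the class of a smooth point. Restricting to $C$ gives
$$h^0(P,mA)\le1+m(m+1)/2.$$
So equality holds, $f_*\mathcal O(m)$ commutes with base change, and all restrictions to $C$ are surjective.

Consequently $\bigoplus f_*\mathcal O(m)$ is locally generated by $u,v,x,y$ of degrees $1,1,2,3$, with one relation
$$y^2=x^3+a(u,v)x+b(u,v).$$
In this normal form $(x,y)$ is unique up to $(c^2x,c^3y)$ with $c$ a unit. Put $\mathcal E=f_*\mathcal O(1)$. Let $\mathcal M$ be the restriction of $A$ to the section $\{u=v=0\}$, and put $\mu=\deg\mathcal M\ge0$. Then $x$ and $y$ span copies of $\mathcal M^2$ and $\mathcal M^3$, and
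$$a\in H^0(S^4\mathcal E\otimes\mathcal M^{-4}),\qquad b\in H^0(S^6\mathcal E\otimes\mathcal M^{-6}).$$
The section lies in the smooth locus and is the zero scheme of a section of $f^*\mathcal E^\vee(1)$. This and adjunction give
$$\mu=2g-2-\deg\mathcal E,\qquad 2g(Z)-2=\mu-\deg\mathcal E .$$
Hence $\deg\mathcal E=g-g(Z)$.

The bundle $\mathcal E$ has no quotient line bundle $\mathcal Q$ of negative degree. Otherwise $b$ would map to zero in $\mathcal Q^6\otimes\mathcal M^{-6}$. Setting $x=y=0$ would then give a section of $f$ on which the nef bundle $A$ is $\mathcal Q$.

This excludes $\dim Y=1$, since there $V$ lies in a line subbundle of $\mathcal E$ of degree at least $g+1$. So $Z=\mathbb P^1$, $\mu=g-2$, and
$$\mathcal E=\mathcal O(d_1)\oplus\mathcal O(d_2),\qquad d_1\ge d_2\ge0,\quad d_1+d_2=g.$$
By normality $(a,b)\ne0$. Hence $d_1\ge\mu$, that is, $d_2\le2$.

The quotient of $\tilde X$ by $y\mapsto-y$ is a toric $\mathbb P(1,1,2)$-bundle $\tilde T$. Its homogeneous coordinates $t_0,t_1,u,v,x$ have classes
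$$P,\quad P,\quad A-d_1P,\quad A-d_2P,\quad 2A-2\mu P.$$
Here $2D=6A-6\mu P$. This is the class of the monomial $x^2u^2(t_0t_1)^{2-d_2}$, whose divisor is at most $2\partial$.

The involution acts on $R$, with invariants spanned by monomials. So the quotient $T$ of $X$ is toric, and $\tilde T\to T$ is small. Thus $X$ is a toric double cover. The elements $ut_0^it_1^{d_1-i}$, $vt_0^{d_2}$, $xt_0^{2\mu}$ and $yt_0^{3\mu}$ generate the fraction field of $R$, so $(*)$ applies. This proves Theorem 1.4. ∎

## 2. The Cartier operator at a complete intersection point

**(2.1)** Let $X$ be a Fano threefold, $F$ the absolute Frobenius, and $j:U\to X$ the inclusion. The sheaf $\Omega$ has projective dimension at most one. So it has depth at least two at closed points, and $\Omega=j_*\Omega^1_U$. The sheaf $\mathcal B=F_*\mathcal O_X/\mathcal O_X$ of exact forms also has depth at least two.

Let $\iota:\mathcal Z\hookrightarrow F_*\Omega$ be the sheaf of forms that are closed on $U$. The Cartier operator on $U$ gives an exact sequence of $\mathcal O_X$-modules
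$$0\to\mathcal B\to\mathcal Z\xrightarrow{\ C\ }\Omega\to0 .$$
Surjectivity holds at the singular points too, because $C(a^pb^{p-1}db)=a\,db$.

**(2.2)** An *admissible datum* at a singular point $x$ consists of the following:

- a presentation $\mathcal O_{X,x}=\Lambda/(f_1,\dots,f_c)$, where $\Lambda$ is the local ring of a smooth variety of dimension $n=3+c$ at a closed point;
- an ideal $\mathfrak a\subset\Lambda$ generated by a system of parameters $a_1,\dots,a_n$, with $f_1\in\mathfrak a^2$ and $f_2,\dots,f_c\in\mathfrak a$.

The module $T^1_x=\mathcal Ext^1(\Omega,\mathcal O_X)_x$ is the cokernel of the Jacobian map $\mathcal O_{X,x}^n\to\mathcal O_{X,x}^c$. The derivatives of $f_1$ lie in $\mathfrak a$. So the first coordinate defines a surjection
$$T^1_x\to\Lambda/\mathfrak a .$$
By local duality this is dual to a submodule $N_x\subset H^2_x(\Omega)$.

Explicitly, the conormal sequence gives inclusions
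$$H^2_x(\Omega)\subset H^3_x(\mathcal O_X)^c\subset H^n_x(\Lambda)^c .$$
Then $N_x$ is the annihilator of $\mathfrak a$ in the first summand. It is generated by $\big([1/(a_1\cdots a_n)],0,\dots,0\big)$.

**Lemma 2.3.** *For every $\nu\in N_x$ there is $\tilde\nu\in H^2_x(\mathcal Z)$ with $C\tilde\nu=\nu$ and $\iota\tilde\nu\in N_x$.*

*Proof.* We compute on a universal example. Let $S$ be the polynomial ring in the coefficients of one quadratic form and $c-1$ linear forms in $n$ variables. Let $Q\subset\mathbb P^{c+2}_S$ be their common zero scheme. It is a vector bundle over $\mathbb P^{c+2}$, so it is smooth over $k$.

The Koszul resolution of $\mathcal O_Q$ involves $\mathcal O(-i)$ for $0\le i\le c+1$. The twist $\mathcal O(-c-1)$ occurs only as its last term. Therefore:

- $\mathcal O_Q$ has no higher cohomology;
- $\mathcal O_Q(-1)$ has no cohomology;
- $\mathcal O_Q(-2)$ has only $H^2=H^{c+2}(\mathbb P^{c+2}_S,\mathcal O(-c-3))\cong S$.

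By Bott's formula, $\Omega^1_{\mathbb P^{c+2}}(-i)$ has no cohomology for $1\le i\le c+1$. The conormal sequence of $Q$ over $k$ now gives
$$H^1(Q,\Omega^1_{Q/k})=Sh\oplus S\epsilon .$$
Here $h$ is the class of $\mathcal O(1)$, and $\epsilon$ maps to the standard generator of $H^2(\mathcal O_Q(-2))$.

The sheaf of exact forms on $Q$ has $H^2=0$. So $\epsilon=C\tilde\epsilon$ for some class $\tilde\epsilon$ in $H^1$ of the sheaf of closed forms. Write $\iota\tilde\epsilon=\alpha h+\beta\epsilon$ with $\alpha,\beta\in S$.

Express $f_1$ as a quadratic form, and $f_2,\dots,f_c$ as linear forms, in the $a_i$ with coefficients in $\Lambda$. The $a_i$ and these coefficients define a map from the punctured spectrum of $\Lambda$ to $\mathbb P^{c+2}_S$. The preimage of $Q$ is the punctured spectrum $U_x$ of $\mathcal O_{X,x}$.

Pull back to $H^1(U_x,\Omega)=H^2_x(\Omega)$. The class $h$ goes to zero, since $\mathcal O(1)$ becomes trivial. The Koszul and conormal sequences are compatible with pull-back, so $\epsilon$ goes, up to sign, to the generator of $N_x$ in (2.2). The maps $C$ and $\iota$ commute with pull-back. So the pull-back of $\tilde\epsilon$ proves the lemma for this generator. Multiplying it by $p$-th powers proves the lemma for all of $N_x$. ∎

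## 3. Obstructions for Fano threefolds

**(3.1)** Fix admissible data at some of the singular points, and put $N_x=0$ at the others. Trivialize $A$ near each singular point. For $m\ge0$ define
$$\Phi_m=\{\eta\in H^1(U,\Omega(-m)) : \text{the image of $\eta$ in $H^2_x(\Omega)$ lies in $N_x$ for all } x\}.$$
There is an exact sequence
$$0\to H^1(X,\Omega(-m))\to\Phi_m\to\bigoplus_x N_x\to H^2(X,\Omega(-m)).$$
So $\Phi_m$ is finite-dimensional. By Serre duality, $\Phi_m=0$ if and only if $\operatorname{Ext}^2(\Omega,\mathcal O(m-1))=0$ and the map
$$\operatorname{Ext}^1(\Omega,\mathcal O(m-1))\to\bigoplus_x\Lambda_x/\mathfrak a_x$$
is surjective. By Serre vanishing this holds for $m\gg0$. We want it for $m=1$.

**Lemma 3.2.** *Suppose $H^2(X,\mathcal B(-m))=0$ and $H^0(U,\Omega^2_U(-pm))=0$. Then $\dim\Phi_m\le\dim\Phi_{pm}$. If $m=0$, every class in $\Phi_0$ is represented by a cocycle of closed forms.*

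*Proof.* Let $\tilde\Phi\subset H^1(U,\mathcal Z(-m))$ consist of the classes whose local components $\tilde\nu_x$ satisfy $C\tilde\nu_x\in N_x$ and $\iota\tilde\nu_x\in N_x$. We have maps
$$\Phi_m\xleftarrow{\ C\ }\tilde\Phi\xrightarrow{\ \iota\ }\Phi_{pm}.$$
The first is linear and the second is Frobenius-semilinear. The second is injective, because $(F_*\Omega/\mathcal Z)(-m)$ embeds in $F_*(\Omega^2(-pm))$ on $U$.

We show that the first is surjective. Let $\eta\in\Phi_m$ have local components $\nu_x$, and lift them to $\tilde\nu_x$ by Lemma 2.3. The image of $(\tilde\nu_x)$ in $H^2(X,\mathcal Z(-m))$ is killed by $C$. It therefore vanishes, since $H^2(\mathcal B(-m))=0$. So $(\tilde\nu_x)$ comes from some $\tilde\eta\in\tilde\Phi$. The difference $\eta-C\tilde\eta$ lies in $H^1(X,\Omega(-m))$. By the same vanishing, this group is the image of $H^1(X,\mathcal Z(-m))$.

This proves the inequality. For $m=0$ it also shows that $\iota$ is bijective, since $k$ is perfect. ∎

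Now let $X$ be embedded, and let $\hat U\subset V^\vee$ be the punctured affine cone over $U$. For $y\in\hat U$ let $\mathcal N_y\subset V$ be the annihilator of $T_y\hat U$. It has dimension $g-2$.

**Lemma 3.3.** *If $X$ is embedded, no non-zero quadratic form $\lambda$ on $V$ vanishes on all the $\mathcal N_y$.*

*Proof.* Suppose $\lambda$ does. Let $\ell:V\to V^\vee$ be its polarization, which is symmetric and non-zero. The conormal bundle
$$\mathcal N=\{(y,n):y\in\hat U,\ n\in\mathcal N_y\}\subset V^\vee\times V$$
is Lagrangian, and $\lambda(n)$ vanishes on it. So the Hamiltonian vector field $(\ell(n),0)$ is tangent to $\mathcal N$. Taking its arcs, we find:

$(\dagger)$ For $(y,n)\in\mathcal N$, the pair $(y+t\ell(n),n)$ is a $k[t]/(t^5)$-point of $\mathcal N$.

The equations of $X$ have degree at most $4$, so they vanish identically on $y+t\ell(n)$. Thus the projective space $L_y$ spanned by $y$ and $\ell(\mathcal N_y)$ lies in $X$. Take $y$ general. There are three cases.

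*Case $\dim L_y\ge2$.* A plane $\Pi\subset X$ has normal bundle $\mathcal O(-2)$ on $\Pi\cap U$. So $\operatorname{Hom}(I_\Pi,\mathcal O_\Pi)=0$, and $X$ contains only finitely many planes. This case cannot occur.

*Case $\dim L_y=0$.* If $\ell(\mathcal N_y)=0$ for general $y$, then by symmetry $\operatorname{im}\ell\subset T_y\hat U$. This gives a non-zero section of $T_X(-1)$, which is excluded.

Otherwise $\ell(\mathcal N_y)=ky$ for general $y$. Then $\ell$ is surjective, hence bijective, and $\dim\mathcal N_y=1$. So $X$ is a quartic in $\mathbb P^4$. But it lies on the quadric $\lambda(\ell^{-1}y)=0$, which is impossible.

*Case $\dim L_y=1$.* Put $L=L_y$. The variety $X$ is not a cone, since $H^0(T_X(-1))=0$, and it has finitely many singular points. So $L\subset U$. The bundle $\mathcal F=N_{L/X}^\vee(1)$ has rank two and degree $3$. It is generated by the space $V_L$ of linear forms vanishing on $L$. In particular its summands have degree at most $3$.

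The kernel of $V_L\to\mathcal F|_y$ is $\mathcal N_y$. Let $n\in\mathcal N_y$ with $\ell(n)\notin ky$. By $(\dagger)$, the corresponding section of $\mathcal F$ vanishes to order at least $5$ at $y$. So it is zero. Such $n$ span $\mathcal N_y$, so $\mathcal F$ is generated by two sections. It is then trivial, contradicting $\deg\mathcal F=3$. ∎

Recall that $X$ is *$F$-split* if $\mathcal O_X\to F_*\mathcal O_X$ splits. Call a Fano threefold *good* if it is embedded, or if it is $F$-split and $H^0(T_X(-4))=0$. In both cases $H^1(\mathcal O(m))=H^2(\mathcal O(m))=0$ for all $m$.

**Theorem 3.4.** *Let $X$ be a good Fano threefold, with admissible data at some of its singular points. Then $\operatorname{Ext}^2(\Omega,\mathcal O_X)=0$, and*
$$\operatorname{Ext}^1(\Omega,\mathcal O_X)\to\bigoplus_x\Lambda_x/\mathfrak a_x$$
*is surjective.*

*Proof.* We must show that $\Phi_1=0$. Note that $\Omega^2_U=T_U(-1)$.

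Suppose $X$ is $F$-split with $H^0(T_X(-4))=0$, and let $m\ge1$. Then $\mathcal B(-m)$ is a summand of $F_*\mathcal O(-pm)$, so it has $H^2=0$. Since $V\ne0$, we also have $H^0(T_X(-pm-1))=0$. Lemma 3.2 gives
$$\dim\Phi_1\le\dim\Phi_p\le\dim\Phi_{p^2}\le\cdots,$$
and these groups eventually vanish.

Now suppose $X$ is embedded. Lemma 3.2 applies with $m=0$, because $H^2(\mathcal O_X)=H^3(\mathcal O_X)=H^0(T_X(-1))=0$.

We work on $\hat U$, where linear forms have weight one. Let $e$ be the Euler vector field and $i_e$ contraction with it. Since $\omega_U=\mathcal O(-1)$, there is a nowhere vanishing $4$-form $\Theta$ of weight one on $\hat U$.

Let $\eta\in\Phi_1$. Represent it on an affine cover of $U$ by a cocycle of $1$-forms on the cone, of weight $-1$ and killed by $i_e$. Then $\zeta=d\eta$ is a cocycle of $2$-forms of weight $-1$, and $i_e\zeta=-\eta$. It suffices to show that $\zeta$ is a coboundary.

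Let $s\in V$. Then $s\eta\in\Phi_0$, so by Lemma 3.2 the class of
$$d(s\eta)=i_e(ds\wedge\zeta)$$
vanishes in $H^1(U,\Omega^2_U)$. The sheaf $\hat\Omega^3$ of $3$-forms of weight zero fits into an exact sequence
$$0\to\omega_U\to\hat\Omega^3\xrightarrow{\ i_e\ }\Omega^2_U\to0,$$
and $H^1(U,\omega_U)=H^1(X,\mathcal O(-1))=0$. So there are $0$-cochains $\gamma(s)$ of $\hat\Omega^3$, which we may choose linear in $s$, with
$$\delta\gamma(s)=ds\wedge\zeta .$$
Here $\delta$ is the Čech differential.

Now $\delta(ds\wedge\gamma(s))=0$. So $ds\wedge\gamma(s)$ is a global $4$-form of weight one, and
$$ds\wedge\gamma(s)=\lambda(s)\,\Theta$$
for a constant $\lambda(s)\in k$. The function $\lambda$ is a quadratic form on $V$. If $s\in\mathcal N_y$, then $ds$ vanishes at $y$, so $\lambda(s)=0$. By Lemma 3.3, $\lambda=0$.

On each open set of the cover, the pairing
$$(s,s')\longmapsto ds'\wedge\gamma(s)/\Theta$$
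is therefore alternating. At $y$ it vanishes for $s'\in\mathcal N_y$, hence also for $s\in\mathcal N_y$. So it descends to a bivector field on $\hat U$ over that open set. Contracting this bivector with $\Theta$, with the appropriate sign, gives a $0$-cochain $\theta$ of $2$-forms of weight $-1$ such that
$$\gamma(s)=ds\wedge\theta\qquad\text{for all } s\in V.$$
Then $ds\wedge(\zeta-\delta\theta)=0$ for all $s$. The $ds$ span the four-dimensional cotangent spaces, so $\zeta=\delta\theta$. ∎

**Corollary 3.5.** *If $X$ has only ordinary double points and $A$ is very ample, then $\operatorname{Def}(X)\to\prod_x\operatorname{Def}(X,x)$ is smooth.*

*Proof.* By Theorem 1.4, $X$ is embedded. At each double point take $\mathfrak a$ to be the maximal ideal, so that $\Lambda/\mathfrak a=T^1_x$. By Theorem 3.4, $\operatorname{Def}(X)$ is smooth and the map on tangent spaces is surjective. ∎

## 4. Smoothings

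The following lemma takes the place of generic smoothness.

**Lemma 4.1.** *Let $\mathcal X\to H$ be a flat projective family of Fano threefolds over a smooth irreducible variety. Suppose that for every closed point $b\in H$ and every admissible datum on $X_b$, the Kodaira–Spencer map $T_bH\to\Lambda/\mathfrak a$ is surjective. Then the general fibre is smooth.*

*Proof.* Otherwise some reduced irreducible component $\Sigma$ of the non-smooth locus dominates $H$. The map $\rho:\Sigma\to H$ is finite. Take a general closed point $x\in\Sigma$, over $b\in H$. Near $x$, the variety $\Sigma$ is smooth, $d\rho$ has constant rank, and the fibres have constant embedding dimension $n=3+c$ along $\Sigma$. Put $K=\ker d\rho_x$. Then $\dim K=\dim\operatorname{coker}d\rho_x$.

Near $x$, present $\mathcal X$ by equations $G_1,\dots,G_c$ in a scheme étale over $\mathbb A^n\times H$, with fibre coordinates $z_1,\dots,z_n$. Let $f_i$ be the restriction of $G_i$ to the fibre over $b$. Then $f_i\in\mathfrak m^2$, where $\mathfrak m\subset\Lambda$ is the maximal ideal. For $v\in T_bH$ put $h_v=\partial_vG_1\in\Lambda$. The Kodaira–Spencer map sends $v$ to $h_v \bmod\mathfrak a$.

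The function $G_1$ and all $\partial G_1/\partial z_i$ vanish on $\Sigma$. So a tangent vector $(w,v)\in T_x\Sigma$ satisfies
$$h_v(x)=0,\qquad \operatorname{Hess}f_1(w,\cdot)+dh_v=0\quad\text{at }x.$$
Taking $v=0$ shows that $K$ lies in the kernel of the Hessian. It follows that $dh_v(\tau)=0$ for $\tau\in K$ and $v\in\operatorname{im}d\rho_x$. We obtain a linear map
$$k\oplus K\to(\operatorname{coker}d\rho_x)^\vee,\qquad(\alpha,\tau)\mapsto\big(v\mapsto\alpha h_v(x)+dh_v(\tau)\big).$$
By dimension it kills some $(\alpha,\tau)\ne0$. If $\tau=0$, this contradicts the hypothesis for $\mathfrak a=\mathfrak m$.

If $\tau\ne0$, extend it to a local vector field on $\Sigma$ lying in $\ker d\rho$. This field kills the functions on $H$. So its arc at $x$ lies in the scheme-theoretic fibre of $\Sigma$ over $b$. Choose regular parameters $z_i$ of $\Lambda$ in which the arc is $(0,\dots,0,t)$. Then $f_1$ and all its partial derivatives vanish on $(0,\dots,0,t)$ modulo $t^5$. Hence
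$$f_1\in\mathfrak a^2\quad\text{for}\quad\mathfrak a=(z_1,\dots,z_{n-1},z_n^2).$$
Since $\mathfrak m^2\subset\mathfrak a$, this is an admissible datum. The functional $h\mapsto\alpha h(x)+dh(\tau)$ is non-zero on $\Lambda/\mathfrak a$ and kills every $h_v$. This is again a contradiction. ∎

**Lemma 4.2.** *A Fano threefold as in case 3 of Theorem 1.4 is a fibre of a flat projective family, over an irreducible base, whose general fibre is a good Fano threefold.*

*Proof.* Each $f\in H^0(T,2D)$ defines an algebra structure on $\mathcal O_T\oplus\mathcal O_T(-D)y$ by $y^2=f$. This gives a flat projective family $X_f$ containing $X$. For general $f$, openness and semicontinuity show that $X_f$ is a Fano threefold with $H^0(T_{X_f}(-4))=0$. It remains to split it.

Let $\operatorname{Tr}:F_*\mathcal O_T((1-p)K_T)\to\mathcal O_T$ be the trace map, and put $r=(p-1)/2$. Let $w$ be a section of $-2K_T-2D$ with divisor $2\partial-B_0$. Define
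$$\varphi(a+by)=\operatorname{Tr}(af^rw^r)+\operatorname{Tr}(bw^r)\,y .$$
Since $y^p=f^ry$, this is an $\mathcal O_{X_f}$-linear map $F_*\mathcal O_{X_f}\to\mathcal O_{X_f}$. We define it over the smooth locus of $T$ and extend by reflexivity.

We have $\varphi(1)=\operatorname{Tr}(f^rw^r)\in k$. If $f$ has divisor $B_0$, then $f^rw^r$ has divisor $(p-1)\partial$. Up to a scalar this is the standard splitting of a toric variety, so its trace is non-zero. Hence $\varphi(1)\ne0$ for general $f$. ∎

**Theorem 4.3.** *Every canonical Fano threefold with isolated lci singularities in characteristic $p\ge5$ is smoothable.*

*Proof.* First let $X$ be any good Fano threefold, embedded in $\mathbb P^N$ by a multiple of $A$. We claim that $[X]$ lies in the closure of the locus of smooth threefolds in the Hilbert scheme.

The Euler sequence gives $H^1(T_{\mathbb P^N}|_X)=0$. By the conormal sequence and Theorem 3.4, $H^1(N_{X/\mathbb P^N})=0$, and $H^0(N_{X/\mathbb P^N})\to\operatorname{Ext}^1(\Omega,\mathcal O_X)$ is surjective. As $X$ is lci, the Hilbert scheme is smooth at $[X]$.

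Goodness is an open condition. The vanishing of $H^0(T_X(-j))$ is open by semicontinuity. In the embedded case the rings $R$ form a flat family, and being Cohen–Macaulay and generated in degree one are open. The $F$-split condition says that Frobenius $H^3(\omega_X)\to H^3(\omega_X^p)$ is non-zero. This is open too, because these groups form vector bundles near $[X]$.

So $[X]$ has a smooth irreducible neighbourhood $H$ over which all fibres are good. By Theorem 3.4, the universal family over $H$ satisfies the hypothesis of Lemma 4.1. This proves the claim.

Now let $X$ be canonical, and apply Theorem 1.4. In case 1, $X$ is good. In case 2, it is smoothed by moving the branch divisor. In case 3, embed the family of Lemma 4.2 near $X$ by a large anticanonical multiple. Its general member lies in the closure of the smooth locus of the Hilbert scheme, and therefore so does $X$.

In cases 1 and 3, take an irreducible curve in this closure which passes through $[X]$ and meets the smooth locus. The family over its normalization is a smoothing of $X$. ∎
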